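\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title[Minimal log discrepancies in regularity one]
{The ACC and index conjectures for klt singularities of regularity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lord}{\operatorname{ord}^{\log}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ZZ}{\mathbb{Z}}
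\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}
\begin{abstract}
We prove the ascending chain condition for minimal log discrepancies and Shokurov's index conjecture for $\QQ$-Gorenstein klt singularities of regularity at most one, with boundary coefficients in a finite set of rational numbers. There is no restriction on the dimension or on the size of the minimal log discrepancy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Shokurov \cite{Sho04}, flips terminate if minimal log discrepancies are lower semi-continuous and satisfy the ascending chain condition (ACC). Nakamura and Shibata \cite{NS22} proved semi-continuity for klt hyperquotient singularities, and proofs of the general case have now been given by Landi \cite{Lan} and by Liu \cite{Liu}. This paper concerns the remaining conjecture.

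\begin{conj}[ACC conjecture]\label{conj:ACC}
The minimal log discrepancies $\mld_x(X,\Delta)$ of log pairs of a fixed dimension, with coefficients in a fixed DCC set, satisfy the ACC.
\end{conj}

The known cases include the following:
\begin{itemize}
\item[(\ref{conj:ACC}.1)] Surfaces \cite{Ale93}.
\item[(\ref{conj:ACC}.2)] Toric pairs \cite{Bor97,Amb06} and quotient singularities \cite{NS22}.
\item[(\ref{conj:ACC}.3)] Singularities whose local volume is bounded below, for finite coefficient sets \cite{HLQ}.
\item[(\ref{conj:ACC}.4)] Exceptional singularities, that is, those of regularity zero \cite{HLS}.
\item[(\ref{conj:ACC}.5)] Singularities of regularity one, for minimal log discrepancies close to zero \cite{Mor}.
\end{itemize}
The regularity is the largest dimension of the dual complex of an lc pair $(X,B)$ with $B\ge\Delta$ (Definition \ref{def:reg}). Every surface singularity has regularity at most one.

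We also consider a second conjecture of Shokurov.

\begin{conj}[Index conjecture]\label{conj:index}
The Cartier index of $K_X$ at a klt point $x$ is bounded in terms of $\dim X$ and $\mld_x(X)$.
\end{conj}

\noindent
The klt assumption cannot be dropped \cite{NS}. Our main result settles both conjectures in regularity at most one, for finite sets of rational coefficients.

\begin{thm}[$=$ Theorem \ref{thm:main}]\label{thm:intro}
Fix positive integers $n$ and $m$. Consider the $n$-dimensional klt germs $(X,\Delta,x)$ of regularity at most one such that $K_X$ is $\QQ$-Cartier and $m\Delta$ is integral.
\begin{enumerate}
\item The numbers $\mld_x(X,\Delta)$ satisfy the ACC, and their accumulation points are rational.
\item The Cartier index of $K_X+\Delta$ at $x$ is bounded in terms of $n$, $m$ and $\mld_x(X,\Delta)$.
\end{enumerate}
\end{thm}

This falls short of Conjecture \ref{conj:ACC} itself: we treat neither higher regularity nor infinite coefficient sets. On the other hand, the germs in Theorem \ref{thm:intro} need not have a torus action or be quotients of complete intersections, and their local volumes are not bounded below.

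There are two main steps. The first is a structure theorem. Let $(V,\Delta_V,o)\to(X,\Delta,x)$ be the abelian quasi-\'etale cover defined by the classes of $K_X$ and $m\Delta$.

\begin{thm}[$=$ Theorem \ref{thm:structure}]\label{thm:intro2}
In the setting of Theorem \ref{thm:intro}, suppose that $\mld_x(X,\Delta)\ge\epsilon>0$. Then either the Cartier index of $K_X+\Delta$ is bounded above, or the local volume of $(V,\Delta_V,o)$ is bounded below, in terms of $n$, $m$ and $\epsilon$.
\end{thm}

Thus a sequence of germs with unbounded index has the form $V_i/G_i$, where the $V_i$ have bounded embedding dimension. The groups $G_i$ converge to a one-dimensional group, and its identity component $T$ preserves the equations of $V_i$ up to terms of large degree. Such limit groups go back to the toric case \cite{Law91,Bor97,Amb06}. As in \cite{DL02,NS22}, we represent a divisor computing the minimal log discrepancy by a twisted arc. The second step is to move this arc along $T$ so that its log discrepancy decreases.

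The difficulty is that the arc may have very small order on some coordinates. The terms of large degree are then not negligible. We regard them as a deformation of the $T$-invariant part of the equations. This deformation exists only to finite order, so we replace it by an algebraic one using Artin approximation. Precise inversion of adjunction then moves the arc to the central fibre, where $T$ acts.

We rely on three recent results which are available as preprints: the semi-continuity theorem \cite{Lan,Liu}, the precise inversion of adjunction which Gongyo, Nakamura and Shibata deduce from it \cite{GNS}, and the Birkar--Shokurov conjecture on Cartier divisors \cite{OAI}. They are stated in Theorems \ref{thm:PIA} and \ref{thm:BS}.

Section \ref{sec:pre} fixes notation and lists the results that we quote. Section \ref{sec:structure} proves Theorem \ref{thm:intro2}. Section \ref{sec:arcs} contains the lemmas on twisted arcs and approximation, and Section \ref{sec:move} carries out the second step. Theorem \ref{thm:intro} is proved in Section \ref{sec:main}.

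\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We work over $\CC$ and use the terminology of \cite{Kol13}. We assume $n\ge2$, the case of curves being trivial. At one point we enlarge the ground field to an algebraically closed field isomorphic to $\CC$. The letter $C$ denotes a large constant which depends only on the fixed data and may change from line to line.

\subsection{Log pairs}
A \emph{divisorial valuation} is a positive rational multiple $v=\lambda\ord_E$. Its log discrepancy is denoted by $A_{X,\Delta}(v)$. If $(X,\Delta)$ is lc, then $\mld_x(X,\Delta)$ is the minimum of $A_{X,\Delta}(v)$ over the $\ZZ$-valued divisorial valuations centered at $x$.

\begin{defi}\label{def:reg}
A klt germ $(X,\Delta,x)$ has \emph{regularity at most one} if, for every $\QQ$-divisor $B\ge\Delta$ with $(X,B)$ lc near $x$, no three components of the reduced boundary of a dlt modification of $(X,B)$ meet over $x$.
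\end{defi}

For a rational form $\omega$ of top degree, put $\lord_v(\omega)=\lambda(1+\ord_E\omega)$. This number is unchanged by finite extensions of the function field and by algebraic extensions of the ground field. If $v$ is trivial on a purely transcendental subfield $\CC(p_1,\dots,p_d)$, then $\lord_v(\omega)$ computed over this subfield equals $\lord_v(\omega\wedge dp_1\wedge\dots\wedge dp_d)$ computed over $\CC$.

\begin{lem}\label{lem:mono}
Let $F\subset F'$ be function fields and let $\zeta_1,\dots,\zeta_d$ be a transcendence basis of $F'/F$. Let $v$ be a divisorial valuation of $F'$ which is non-trivial on $F$. For a top form $\omega$ of $F$, we have
\[
\lord_v(\omega\wedge\dlog\zeta_1\wedge\dots\wedge\dlog\zeta_d)\ge\lord_{v|_F}(\omega).
\]
Equality holds if $F'=F(\zeta)$ and $v$ is a Gauss (monomial) extension of $v|_F$.
\end{lem}
\begin{proof}
We may assume $F'=F(\zeta)$. Realize $v|_F$ by a smooth divisor $E$ on a smooth model $Z$. The difference of the two sides is the log discrepancy of $v$ for the snc pair on $Z\times(\mathbb{P}^1)^d$ given by $E$ and the toric boundary.
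\end{proof}

\subsection{Quoted results}

\begin{thm}[{\cite[Theorem 1.1, Corollary 1.4]{Lan}, \cite{Liu}, \cite[Theorem 1.2]{GNS}}]\label{thm:PIA}
Minimal log discrepancies are at most the dimension. If $(X,H+\Delta)$ is plt near a closed point $x\in H$, then $\mld_x(X,H+\Delta)=\mld_x(H,\operatorname{Diff}_H\Delta)$.
\end{thm}

\begin{thm}[\cite{OAI}, for the identity morphism]\label{thm:BS}
There is $\delta=\delta(n,\epsilon)>0$ such that every $n$-dimensional $\epsilon$-lc germ $(X,\Delta,x)$ has a non-zero $g\in\mm_x$ with $(X,\Delta+\delta\dv g)$ lc near $x$.
\end{thm}

\begin{thm}[Birkar]\label{thm:Birkar}
Fix the dimension and $\epsilon>0$.
\begin{enumerate}
\item \cite{Bir21} The $\epsilon$-lc Fano varieties form a bounded family.
\item \cite[Theorem 1.1]{Bir23} Let $Z$ be projective and $\epsilon$-lc, with $-K_Z$ pseudo-effective. The volumes of nef and big $\QQ$-Cartier Weil divisors on $Z$ have a uniform positive lower bound.
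\item \cite[Theorem 1.1]{Bir} There is $\delta>0$ such that, for every $\QQ$-factorial $\epsilon$-lc Mori fibre space $Z\to Z_1$, the base is $\delta$-lc and the fibres over its codimension one points have multiplicities at most $1/\delta$.
\end{enumerate}
\end{thm}

The local volume $\nvol(V,\Delta_V,o)$ of a klt germ is the minimum of $\nvol(v)=A(v)^n\vol(v)$ over the valuations centered at $o$. It is lower semi-continuous in $\QQ$-Gorenstein families, and in particular as a function of the point \cite{BL21}.

\begin{thm}[\cite{LX18,XZ21,XZ25,XZ,Zhu24}]\label{thm:cone}
Let $(V,\Delta_V,o)$ be an $n$-dimensional klt germ with $V$ Gorenstein and $\Delta_V=\frac1m\dv f$, and let a finite abelian group $G$ act on it. There is a $G$-invariant Koll\'ar component, with valuation $\xi$ normalized by $A(\xi)=1$, which has the following properties. Put $V_0=\operatorname{Spec}\operatorname{gr}_\xi\mathcal O_{V,o}$ and $\Delta_0=\frac1m\dv(\operatorname{in}_\xi f)$.
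\begin{enumerate}
\item $(V_0,\Delta_0)$ is klt with the same local volume as $(V,\Delta_V)$, and $\nvol(\xi)\le2\nvol(V,\Delta_V,o)$.
\item On both pairs, $\operatorname{lct}(g)\ge c_n/\xi(g)$ for every non-zero function $g$, where $c_n>0$ depends only on $n$.
\item Suppose $\nvol(V,\Delta_V,o)\ge\epsilon$. Then there is $C=C(n,m,\epsilon)$ such that $\mathcal O(V_0)$ has at most $C$ minimal homogeneous generators, their weights lie in $[1/C,C]$, and its minimal graded free resolution has ranks and weights at most $C$.
\end{enumerate}
\end{thm}

Here $\xi$ is a rational approximation \cite{LX18} of the minimizer of $\nvol$, which is unique up to scaling \cite{XZ21}. Assertion (1) is the stable degeneration theorem \cite{XZ25}, and (2) is the uniform Izumi inequality \cite[Section 3]{Zhu24}. Assertion (3) is the boundedness of K-semistable log Fano cones \cite{XZ}; note that the normalized minimizing Reeb vector takes finitely many values in a bounded family.

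\section{The structure theorem}\label{sec:structure}

\subsection{Two lemmas on varieties of Fano type}

\begin{lem}\label{lem:tower}
Fix $d$, $\epsilon>0$ and $c>0$. There is a positive integer $k$ such that the following hold for every $\QQ$-factorial $\epsilon$-lc variety $Z$ of Fano type with $\dim Z\le d$.
\begin{enumerate}
\item If a Weil divisor $Q$ satisfies $Q\sim_\QQ0$, then $kQ\sim0$.
\item Let $P\ge0$ and $Q$ be Weil divisors with $P\ne0$ and $P\sim_\QQ\rho Q$, where $\rho\ge c$. Suppose that $cP\le B$ for a klt pair $(Z,B)$ with $K_Z+B\sim_\QQ0$. Then $k\rho\in\ZZ$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the dimension. Run a $K_Z$-MMP, ending with a Mori fibre space $Z'\to Z_1$ with general fibre $F$. By Theorem \ref{thm:Birkar}, $F$ is bounded, and hence so is the torsion of $\operatorname{Cl}(F)$. Moreover, every vertical Weil divisor is the pullback of a $\QQ$-divisor with bounded denominators, and the induction hypothesis applies to $Z_1$. Therefore:
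\begin{itemize}
\item[($*$)] A Weil divisor on $Z'$ which is torsion on $F$ has a bounded multiple which is linearly equivalent to the pullback of a Weil divisor on $Z_1$.
\end{itemize}
This proves (1) on $Z'$. It follows on $Z$, since a $\QQ$-linearly trivial exceptional divisor is zero.

We prove (2). Suppose first that the MMP contracts $P$. By (1) on $Z'$, there is a bounded $k'$ such that $k'Q$ is linearly equivalent to an exceptional Weil divisor. That divisor equals $k'P/\rho$. The coefficients of $P$ are at most $1/c$ and $\rho\ge c$, so the denominator of $\rho$ is bounded.

If $P$ is horizontal over $Z_1$, take degrees with respect to a bounded polarization of $F$. Then $\deg P|_F\le\deg(-K_F)/c$, so the integer $\deg Q|_F=\deg P|_F/\rho$ is bounded, as required.

Otherwise $P$ becomes the pullback of a non-zero divisor $P_1$. The canonical bundle formula \cite{Amb05} gives a klt pair $(Z_1,B_1)$ with $K_{Z_1}+B_1\sim_\QQ0$ and $B_1\ge cP_1$. We conclude by ($*$) and induction.
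\end{proof}

\begin{lem}\label{lem:link}
Let $Z$ be a $\QQ$-factorial variety of Fano type of dimension $d$. Let $(Z,B)$ be plt with $N(K_Z+B)\sim0$ and $\lfloor B\rfloor=D_1+D_2$. Suppose that
\[
P=\Gamma+A_1D_1+A_2D_2
\]
is nef and big, where $A_1,A_2>0$ and $\Gamma\ge0$ has bounded denominators. Assume that $\Gamma\le B-D_1-D_2$. Then the Iitaka fibration of $\Gamma$ has general fibre $\mathbb P^1$, and $D_1,D_2$ are sections and are the only horizontal components of $B$. Furthermore, $P^d\ge(A_1+A_2)/C$.
\end{lem}
\begin{proof}
Let $Z'\to U$ be the Iitaka fibration on a minimal model of $\Gamma$, and let $W$ be a common resolution of $Z$ and $Z'$. The centers of $D_1$ and $D_2$ on $Z'$ are disjoint, by the connectedness theorem for $W\to Z'$. One of them dominates $U$ because $P$ is big. Hence both do, by \cite[Theorem 4.40]{Kol13}.

By the negativity lemma, the pullback $P_W$ is at most the pullback of the transform of $P$ on $Z'$. So on a general fibre of $W\to U$, the support of $P_W$ lies over the union of the two centers, and it meets both $D_1$ and $D_2$. It is therefore disconnected. Since $P_W$ is nef and big, the fibre is a curve. Adjunction gives the first assertion.

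Identify $\CC(U)$ with $\CC(D_1)$, and let $(D_1,B_1)$ be given by adjunction. It is a $1/N$-lc pair with $K_{D_1}+B_1\sim_\QQ0$. The pluricanonical form defining $(Z,B)$ is the product of the one defining $(D_1,B_1)$ with a power of $\dlog\zeta$, where $\zeta$ is a coordinate on the generic fibre. Let $E$ be a vertical prime divisor on $Z$, and write $\ord_E|_{\CC(U)}=m_E\ord_{E'}$. Lemma \ref{lem:mono} gives
\[
m_EA_{D_1,B_1}(E')\le A_{Z,B}(E)\le1.
\]
Hence $m_E\le N$, and $E'$ appears on a $\QQ$-factorial terminalization $U^+$ of $(D_1,B_1)$.

It follows that the section ring of $\Gamma$ is the section ring of a big $\QQ$-divisor $\Gamma^+$ on $U^+$ with bounded denominators. Indeed, give $E'$ the coefficient $\min_E\operatorname{coeff}_E(\Gamma)/m_E$, or a large integer if no $E$ lies over $E'$. A minimal model of $\Gamma^+$ is again $1/N$-lc, so $\vol(\Gamma^+)\ge1/C$ by Theorem \ref{thm:Birkar}(2). Let $\Gamma_W$ be the pullback of the semi-ample transform of $\Gamma$ on $Z'$. Then $\Gamma_W\le P_W$, and
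\[
P^d\ge P_W\cdot\Gamma_W^{d-1}\ge(A_1+A_2)\vol(\Gamma^+).\qedhere
\]
\end{proof}

\subsection{Koll\'ar components and complements}\label{subsec:setup}
Let $(X,\Delta,x)$ be as in Theorem \ref{thm:intro}. Let $V\to X$ be the quasi-\'etale cover associated with the subgroup of the local class group generated by $K_X$ and $m\Delta$, and let $G$ be its abelian Galois group. Then $V$ is Gorenstein and $\Delta_V=\frac1m\dv f$ for a semi-invariant $f$. Let $\widetilde S$ be the Koll\'ar component of Theorem \ref{thm:cone}. Its quotient $S$ is the exceptional divisor of a plt blow-up $Y\to X$. Let $(S,\Delta_S)$ be the log Fano pair given by adjunction, and put $A=A_{X,\Delta}(S)$.

By \cite[Theorem 1.8]{Bir19}, there are a multiple $N=N(n,m)$ of $m$ and an lc pair $(X,B)$ with $B\ge\Delta$ and $N(K_X+B)\sim0$ which has $S$ as an lc place. Adjunction gives $(S,B_S)$ with $N(K_S+B_S)\sim0$. Since the regularity is at most one, a $\QQ$-factorial dlt modification $(S',B_{S'})$ of $(S,B_S)$ is plt. Its reduced boundary has at most two components $D_j$ \cite[Proposition 4.37]{Kol13}. The variety $S'$ is $1/N$-lc and of Fano type. We record that
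\begin{equation}\label{eq:two}
\text{every divisor $E$ over $S$ with $A_{S,\Delta_S}(E)<1/N$ is one of the $D_j$.}
\end{equation}
Put $A_j=A_{S,\Delta_S}(D_j)$. The pullback of $B_S-\Delta_S$ to $S'$ is a nef and big divisor
\[
P=\Gamma+\textstyle\sum_jA_jD_j,\qquad 0\le\Gamma\le B_{S'}-\sum_jD_j.
\]

A \emph{homogeneous element} is the leading form $\varphi$ along $S$ of a non-zero rational function $g$ on $X$. We put $\deg\varphi=\ord_Sg$. We write $\Div\varphi$ for the $\QQ$-Cartier divisor $(\dv_Yg-\deg\varphi\cdot S)|_S$ and for its pullback to $S'$, and $D_j(\varphi)$ for its coefficient along $D_j$. Elements of degree zero are rational functions on $S$, and
\[
\Div\varphi\sim_\QQ\frac{\deg\varphi}{A}P.
\]
Let $E$ be a prime divisor on $S$ along which $Y$ has index $\iota$. The coefficient of $E$ in $\Div\varphi$ lies in $\frac1\iota\ZZ$. Its coefficient in $\Delta_S$ lies in $\frac1{m\iota}\ZZ$ and is at least $1-1/\iota$. If $E$ is not one of the $D_j$, then $\iota\le N$. So $\Gamma$, and the part of $\Div\varphi$ away from the $D_j$, have bounded denominators.

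The same discussion applies to $V$, $\widetilde S$ and the pullback of $B$. We mark the corresponding objects with a tilde. Choose a semi-invariant $h$ on $V$ with $\dv h=N(B_V-\Delta_V)$. The order of its character is the Cartier index of $N(K_X+\Delta)$. Its leading form satisfies $\deg\bar h=N\widetilde A$ and $\Div\bar h=N\widetilde P$.

\begin{lem}\label{lem:short}
Suppose that $\mld_x(X,\Delta)\ge\epsilon$ and that $(S,B_S)$ is not klt. After renumbering the $D_j$, there is a homogeneous element $\varphi$ such that
\[
(\deg\varphi,D_1(\varphi))\ne(0,0),\qquad|\deg\varphi|\le CA,\qquad|D_1(\varphi)|\le CA_1.
\]
\end{lem}
\begin{proof}
Theorem \ref{thm:cone}(2), applied on the cone $V_0$, shows that
\begin{equation}\label{eq:alpha}
\ord_EP'\le C\,A_{\widetilde S,\Delta_{\widetilde S}}(E)
\end{equation}
for every divisor $E$ over $\widetilde S$ and every effective $P'\sim_\QQ\widetilde P$. Put $\epsilon'=\min\{\epsilon,1/N\}$. If $(X,\Delta)$ is $\epsilon'$-lc near $x$, take the leading form of the function in Theorem \ref{thm:BS} and use \eqref{eq:alpha}.

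Otherwise there is a divisor $H$ with $A_{X,\Delta}(H)<\epsilon'$ whose center strictly contains $x$. It is an lc place of $(X,B)$. Extract $H$ alone over $Y$, if it is exceptional. The pullback of $S$ is then its strict transform, and it meets $H$ in codimension two. At a generic point of the intersection, the pair is a toric surface pair of some index $\iota$. This point defines an lc place of $(S,B_S)$, say $D_1$, and $A_1=A_{X,\Delta}(H)/\iota$.

The pairs $(\deg\varphi,D_1(\varphi))$ form a lattice in $\RR^2$. A point $(u_1,u_2)$ of the dual lattice with positive coordinates defines the $\ZZ$-valued toric valuation $u_1\ord_S+(u_2/\iota)\ord_H$. It is centered at $x$ and has log discrepancy $u_1A+u_2A_1$. Thus the triangle with vertices $(0,0)$, $(\epsilon/A,0)$ and $(0,\epsilon/A_1)$ has no interior lattice point. By the flatness theorem its lattice width is at most $3$, which gives $\varphi$.
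\end{proof}

\subsection{Proof of the structure theorem}

\begin{thm}\label{thm:structure}
In the setting of Subsection \ref{subsec:setup}, suppose that $\mld_x(X,\Delta)\ge\epsilon$. There is $C=C(n,m,\epsilon)$ such that the Cartier index of $K_X+\Delta$ is at most $C$, or $\nvol(V,\Delta_V,o)\ge1/C$.
\end{thm}
\begin{proof}
We have $\nvol(\xi)=\widetilde A\cdot\widetilde P^{n-1}$ and $\widetilde A\ge\epsilon$. By Theorem \ref{thm:cone}(1), we may assume that $\widetilde A\cdot\widetilde P^{n-1}$ is as small as we wish, and we have to bound the index.

If $(\widetilde S,\Delta_{\widetilde S})$ is $\delta$-lc, then its coefficients have denominators bounded in terms of $\delta$, and Theorem \ref{thm:Birkar}(2) bounds $\widetilde P^{n-1}$ below in terms of $\delta$. Hence some $\widetilde D_j$ exists and has $\widetilde A_j$ as small as we wish. Take $\varphi$ from Lemma \ref{lem:short}, and let $\widetilde D_1$ lie over $D_1$. The ratios $\deg\varphi/A$ and $D_1(\varphi)/A_1$ do not change on passing to $V$.

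\emph{Step 1. We show that $\deg\varphi/A=D_1(\varphi)/A_1$.} We compute on $V$.

Suppose that there are two divisors $\widetilde D_j$. By Lemma \ref{lem:link}, $\widetilde A\widetilde A_1$ is small. The number
\[
\deg\bar h\cdot\widetilde D_1(\varphi)-\deg\varphi\cdot\widetilde D_1(\bar h)
\]
is the order of a rational function on $\widetilde S$, so it is an integer. Its absolute value is at most $C\widetilde A\widetilde A_1$. It is therefore zero, which is the claim.

Suppose that there is only one. Put $\Theta=B_{\widetilde S'}-\widetilde\Gamma-\widetilde D_1$, and fix a large constant $k$. Since $\widetilde A_1$ is small, \eqref{eq:alpha} shows that
\[
K_{\widetilde S'}+\Theta+k\widetilde P\sim_\QQ k\widetilde P-\widetilde\Gamma-\widetilde D_1
\]
is not pseudo-effective. As $\widetilde P$ is semi-ample, an MMP for this divisor ends with a $1/N$-lc Mori fibre space. Let $F$ be a general fibre with a bounded polarization. Then $0<\deg\widetilde P|_F\le C/k$. Hence $\widetilde\Gamma|_F=0$ and $\deg\widetilde P|_F=\widetilde A_1\deg\widetilde D_1|_F$. The part of $\Div\varphi$ away from $\widetilde D_1$ has degree
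\[
\bigl(\deg\varphi/\widetilde A-\widetilde D_1(\varphi)/\widetilde A_1\bigr)\deg\widetilde P|_F
\]
on $F$. This number has bounded denominator and absolute value at most $C/k$. So it is zero, and the claim follows.

\emph{Step 2.} We return to $X$. After inverting $\varphi$ if necessary, the common ratio is $1/\rho$ with $\rho\ge1/C$. If $D_2$ exists, take degrees on the general fibre in Lemma \ref{lem:link}. The horizontal coefficients of $\Div\varphi$ away from $D_1$ and $D_2$ are integers, so $D_2(\varphi)\equiv A_2/\rho\pmod\ZZ$. Multiplying $\varphi$ by a rational function on $S$, we may assume that $D_j(\varphi)=A_j/\rho$ for all $j$. The part $Q$ of $\Div\varphi$ away from the $D_j$ then satisfies $\Gamma\sim_\QQ\rho Q$.

Suppose $\Gamma\ne0$. The average of $B_{S'}$ and a klt Calabi--Yau boundary on $S'$ is klt and is at least $\Gamma/2$. Lemma \ref{lem:tower} gives a bounded multiple $k$ of $N$ such that $k\rho\in\ZZ$ and $k\Gamma-k\rho Q=\dv\psi$ for some $\psi\in\CC(S)$. Then $\bar h^{k/N}$ and $\varphi^{k\rho}\psi$ have the same degree and the same divisor. They are proportional, so $\bar h^{k/N}$ is $G$-invariant.

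Suppose $\Gamma=0$. By Lemma \ref{lem:tower}(1), there are a bounded $k$ and $\psi\in\CC(S)$ with $\Div(\varphi^k\psi)=(k/\rho)P$. Up to constants, $\bar h=\kappa^\beta$ and $\varphi^k\psi=\kappa^\alpha$ for a homogeneous element $\kappa$ on $V$ and coprime positive integers with $\alpha/\beta=k/(N\rho)$. Take a prime divisor on $\widetilde S$ in the support of $\Div\kappa$, with index $\iota$. Its coefficient in $B_{\widetilde S}$ is at least $1-1/\iota+\beta/(N\iota)$, so $\beta\le N$. Thus $\alpha$ is bounded and $\bar h^\alpha$ is $G$-invariant.

In both cases the character of $h$ has bounded order.
\end{proof}

\section{Twisted arcs and approximation}\label{sec:arcs}

We encode a Gorenstein pair as a solution of a system of polynomial equations.

\begin{defi}\label{def:datum}
Let $R$ be the completion or the henselization of an affine space at a point, with coordinates $x_j$. A \emph{datum of codimension $c$} over $R$ consists of:
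\begin{itemize}
\item a complex $\mathsf P_c\to\dots\to\mathsf P_1\to\mathsf P_0=R$ of free modules with bases, where $\mathsf P_c$ has rank one and the entries $F_1,\dots,F_l$ of the last map lie in $\mm_R$;
\item a null-homotopy of the multiplication by $F_k$ on $\mathsf P_\bullet$, for each $k$;
\item a chain map from the Koszul complex of $F_1,\dots,F_c$ to $\mathsf P_\bullet$ which is the identity in degree zero;
\item an element $f\in R$.
\end{itemize}
Its \emph{entries} are $f$ and the entries of all these matrices. We denote by $b\in R$ the degree $c$ component of the chain map. We also fix a set $I$ of all but $c$ of the coordinates, and put $\mu=\det(\partial F_k/\partial x_j)_{k\le c,\,j\notin I}$. If $c=0$, then $b=\mu=1$.
\end{defi}

For given ranks, data are the solutions of a fixed polynomial system over $\ZZ$. Let $V=V(F_1,\dots,F_l)$. If $\operatorname{codim}V\ge c$, then $\mathsf P_\bullet$ is a resolution by the acyclicity lemma, so $V$ is Gorenstein of codimension $c$. Dualizing the chain map sends a generator of $\omega_V$ to the class of $b$ in $R/(F_1,\dots,F_c)$. Hence
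\begin{equation}\label{eq:link}
bF_k\in(F_1,\dots,F_c)\quad\text{for all }k.
\end{equation}
If moreover $V$ is normal and $\mu|_V\ne0$, then $\Omega=b\,dx_I/\mu$ generates $\omega_V$. In particular, $b$ divides $\mu$ on $V$.

Let $O$ be a complete discrete valuation ring containing the ground field, with uniformizer $t$ and algebraically closed residue field. For $\theta\in\QQ^M$, an \emph{arc of type $\theta$} is a tuple $\gamma$ with $\gamma_j\in t^{\theta_j}\operatorname{Frac}(O)$ and $\ord\gamma_j>0$. The type matters only modulo $\ZZ^M$. For a finite diagonal group $G$, put
\[
N_G=\{\theta\in\QQ^M\mid\exp(2\pi i\theta)\in G\}.
\]
If $G$ preserves $V$, then every $\ZZ$-valued divisorial valuation of $V/G$ centered at the origin is induced by an arc on $V$ whose type lies in $N_G$ (cf.\ \cite{DL02} and \cite[Section 3]{NS22}). Indeed, each $x_j$ has a $G$-invariant power, and units of $O$ have roots in $O$.

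\begin{lem}\label{lem:Hensel}
Suppose that a datum defines a normal algebraic germ $V$ of codimension $c$, on which the $x_j$ are algebraic functions. Let $\gamma$ be an arc such that $\gamma_I$ induces a divisorial valuation $\nu$ on the field of rational functions in $x_I$. Suppose that
\[
\ord F_k(\gamma)>2\ord(\mu f)(\gamma)\quad\text{for all }k.
\]
Then there is an arc $\gamma'$ on $V$ with $\gamma'_I=\gamma_I$ and $\ord(\gamma'-\gamma)\ge\min_k\ord F_k(\gamma)-\ord\mu(\gamma)$. It induces a divisorial valuation $w$, and
\begin{equation}\label{eq:A}
A_{V,\frac1m\dv f}(w)=\lord_\nu(dx_I)+\ord b(\gamma)-\ord\mu(\gamma)-\tfrac1m\ord f(\gamma).
\end{equation}
If the datum is $G$-equivariant and $\gamma$ has type $\theta\in N_G$, then so does $\gamma'$, and $w$ is $\ZZ$-valued on $V/G$.
\end{lem}
\begin{proof}
Newton's method solves $F_1=\dots=F_c=0$ in the variables outside $I$ with the stated estimate, and it preserves the type in the equivariant case. As $\mu\in(b,F_1,\dots,F_l)$, we have $\ord b(\gamma)\le\ord\mu(\gamma)$. So the orders of $b$, $\mu$ and $f$ are the same on $\gamma$ and $\gamma'$. By \eqref{eq:link}, $\gamma'$ lies on $V$. Since $x_I$ is a transcendence basis of the function field, $w$ is an extension of $\nu$ to a finite field extension. Formula \eqref{eq:A} follows from $\Omega=b\,dx_I/\mu$.
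\end{proof}

\begin{lem}\label{lem:stable}
There is $L=L(n,m,\epsilon)$ with the following property. Suppose that a datum defines an $n$-dimensional algebraic klt germ $(V,\frac1m\dv f)$ of local volume at least $\epsilon$. Then so does every datum over the henselization which is congruent to it modulo $\mm^L$.
\end{lem}
\begin{proof}
Let $(V',f')$ be given by the second datum, so that $\mathcal O_V/\mm^L=\mathcal O_{V'}/\mm^L$. Use this identification to lift the generators in Theorem \ref{thm:cone}(3) to $\mathcal O_{V'}$, and filter $\mathcal O_{V'}$ by their weights. The associated graded ring agrees with $\mathcal O(V_0)$ in weights less than $L/C$. For $L$ large, it is therefore a quotient of $\mathcal O(V_0)$, and $\dim V'\le n$. Hence $V'$ is Gorenstein of dimension $n$. Since $\mathcal O(V_0)$ is a domain of dimension $n$, the two graded rings are equal. As $\xi(f)\le m\,A_V(\xi)$ is bounded, $f$ and $f'$ have the same initial form. So $(V',\frac1m\dv f')$ degenerates to $(V_0,\Delta_0)$. The assertion follows from inversion of adjunction and the lower semi-continuity of local volumes.
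\end{proof}

\begin{lem}\label{lem:Artin}
Fix a diagonal algebraic group, the ranks of a datum, and the characters of its basis vectors and of $f$. For every $L$ there is $L'$ such that every equivariant solution modulo $\mm^{L'}$ of the equations for a datum is congruent modulo $\mm^L$ to an equivariant datum over the henselization. Its entries can be taken to be linear combinations of monomials with coefficients in the henselization of the ring of invariants.
\end{lem}
\begin{proof}
The semi-invariants of a given character form a finitely presented module over the ring of invariants. So equivariant data are described by a fixed polynomial system over that ring. Apply strong approximation over its completion \cite{PP75}, and then Artin approximation \cite{Art69}.
\end{proof}

\section{Moving arcs along a limit torus}\label{sec:move}

\subsection{Setting}\label{subsec:limit}
Let $(V_i,\frac1m\dv f_i,o_i)$ be a sequence of $n$-dimensional Gorenstein klt germs whose local volumes are bounded below. Let a finite abelian group $G_i$ act on the $i$-th germ, freely in codimension one, with $f_i$ semi-invariant. Let $(X_i,\Delta_i,x_i)$ be the quotient, and put $a_i=\mld_{x_i}(X_i,\Delta_i)\le n$. We pass to subsequences freely and often omit the index $i$.

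Lift semi-invariant minimal generators of $\mathcal O(V_0)$ to semi-invariant functions $x_1,\dots,x_M$ on $V$. We may assume that $M$ is constant. An equivariant minimal free resolution of $\widehat{\mathcal O}_V$ over $\CC[[x]]$ extends to an equivariant datum of codimension $M-n$. This resolution is a direct summand of a lift of the graded resolution of $V_0$. Hence, by Theorem \ref{thm:cone}(3), its ranks are bounded and each basis vector has the character of a monomial of bounded degree. The same holds for $f$. We may assume that the ranks and the exponents of these monomials are constant. Each entry $\phi$, and also $\mu$, then has the character of a fixed Laurent monomial $x^{\alpha_\phi}$.

Some Jacobian minor of the equations of $V_0$ is non-zero on $V_0$. So we can choose $I$ and $F_1,\dots,F_c$ such that $\xi(\mu)$ is bounded. By Theorem \ref{thm:cone}(2), the log canonical thresholds of $\mu f$ and of the $x_j$ are bounded below. Consequently there is a fixed rational $\delta>0$ such that
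\begin{equation}\label{eq:aux}
\bigl(V,\tfrac1m\dv f+\delta\dv(\mu f)\bigr)\text{ is klt, with local volume bounded below.}
\end{equation}

Let $\Lambda_i\subset\ZZ^M$ be the lattice of $G_i$-invariant exponents. By a diagonal argument, we may assume that each $\alpha\in\ZZ^M$ lies either in almost all or in finitely many of the $\Lambda_i$. Those of the first kind form a lattice $\Lambda$. It defines a diagonal group $G_\infty$ which contains almost all $G_i$. Let $T$ be its identity component and let $\mathfrak t=\Lambda^\perp\subset\RR^M$. The index of $G_i\cap T$ in $G_i$ is bounded. No non-trivial character of $T$ is trivial on $G_i\cap T$ for infinitely many $i$. Therefore the lattices $N_{G_i}\cap\mathfrak t$ become dense in $\mathfrak t$.

\subsection{The case of a one-dimensional torus}

\begin{prop}\label{prop:move}
Suppose that $\dim T\le1$ and that the Cartier indices of $K_{X_i}+\Delta_i$ tend to infinity. Then, along a subsequence, $a_i$ converges to a rational number $a$ and $a_i>a$ for all $i$.
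\end{prop}
\begin{proof}
The orders of the $G_i$ are unbounded, so $\mathfrak t=\RR e$ for a primitive $e\in\ZZ^M$. We have $N_G\cap\mathfrak t=\frac1r\ZZ e$, where $r=r_i\to\infty$.

Let $\phi$ be an entry or $\mu$. Put $\wt\phi=e\cdot\alpha_\phi$, and write $\phi=\sum_{k\in\ZZ}\phi_{(k)}$, where $\phi_{(k)}$ collects the monomials of $e$-weight $\wt\phi+kr$. The monomials with $k\ne0$ have degree at least $r/C$. Hence, for any arc $\gamma$,
\begin{equation}\label{eq:error}
\ord(\phi-\phi_{(0)})(\gamma)\ge\frac rC\min_j\ord\gamma_j.
\end{equation}
Put
\[
\chi=\sum_{j\in I}e_j+\wt b-\wt\mu-\tfrac1m\wt f.
\]
Then $G\cap T$ acts on $\Omega^{\otimes m}/f$ with weight $m\chi$. As the Cartier indices are unbounded, $\chi\ne0$.

Let $v$ be a valuation of $V$ extending a divisor that computes $a_i$. Let $\gamma$ be an arc inducing $v$, and put $\theta_j=v(x_j)>0$, so that $\theta\in N_G$. The numbers $\theta_j$ and $v(\mu f)$ are bounded.

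\emph{Step 1. The numbers $r\min_j\theta_j$ are bounded.}
Suppose that they tend to infinity. Put $\tau=\lambda t^{\pm1/r}$, where $\lambda$ is a new transcendental adjoined to the residue field. Consider the arc $(\tau^{e_j}\gamma_j)_j$, whose type $\theta\pm e/r$ lies in $N_G$. By \eqref{eq:error}, the value of $\phi$ on it is $\tau^{\wt\phi}\phi(\gamma)$, up to an error whose order tends to infinity. So Lemma \ref{lem:Hensel} applies. By \eqref{eq:A} and Lemma \ref{lem:mono}, the resulting valuation has log discrepancy at most $a_i\pm\chi/r$. One choice of sign contradicts the definition of $a_i$.

\emph{Step 2. The limit.}
We may now assume that $r\theta_1$ is bounded. We have $N_G\subset\frac1q\ZZ^M+\RR e$ for a fixed $q$. Hence $e_1\ne0$, and we choose the sign of $e$ so that $e_1>0$. Put
\[
\sigma=\theta_1/e_1>0,\qquad\theta^*=\theta-\sigma e.
\]
After replacing $q$ by $qe_1$, we have $q\theta^*\in\ZZ^M$, and hence $qr\sigma\in\ZZ$. So we may assume that $\theta^*$ and $r\sigma$ are constant. Then $\sigma\to0$ and $\theta_j^*\ge0$. Moreover, $e_j>0$ whenever $\theta_j^*=0$.

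The form $\Omega^{\otimes m}/f$ becomes $G$-invariant after division by a fixed Laurent monomial of $e$-weight $m\chi$. It follows that $a_i-\chi\sigma\in\frac1{mq}\ZZ$. We may therefore assume that
\[
a_i=a+\chi\sigma
\]
for a fixed rational number $a$. It remains to exclude the case $\chi<0$, which we assume from now on.

\emph{Step 3. A change of coordinates.}
Adjoin a variable $s$ and take the Gauss extension of $v$ with $v(s)=\sigma$. Put
\[
y_j=x_j/s^{e_j},\qquad z=s^r.
\]
Write $y'$ for the coordinates with $\theta^*_j>0$ and $y''$ for the others. Choose $d$ of the coordinates $y''$, indexed by a set $J$, whose residues form a transcendence basis of the field generated by the residues of $y''$. Adjoin variables $p_j$ for $j\in J$, and take the Gauss extension with $v(y_j-p_j)=1$. It is trivial on $\CC(p_J)$. Let $K$ be the algebraic closure of $\CC(p_J)$, and extend $v$ to $K(V)(s)$.

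The residues of the $y_j$ now form a $K$-point $p$ with $y'(p)=0$. The tuple $(y-p,z)$ gives an arc over $K$ of type $(\theta^*,r\sigma)$. By Lemma \ref{lem:mono}, computing over $K$, we have
\begin{equation}\label{eq:forward}
\lord_v(\Omega\wedge\dlog s)-\tfrac1mv(f)=a_i+d.
\end{equation}

\emph{Step 4. An algebraic deformation.}
Fix a large integer $L$. We will take $i$ large in terms of $L$.

The series $\phi_{(0)}$ form a $T$-equivariant solution modulo $\mm^{\lfloor r/C\rfloor}$. Lemma \ref{lem:Artin} gives a $T$-equivariant algebraic datum $\phi^\natural$ which agrees with it to any prescribed order. Since the weights of $y''$ are positive, a monomial of weight $\wt\phi$ and of bounded degree in $y'$ has bounded degree. So we can arrange that $\phi^\natural\equiv\phi_{(0)}$ modulo $(y')^{L}$.

By Lemma \ref{lem:stable}, the germ $V^\natural$ satisfies \eqref{eq:aux}, with a bound independent of $L$. The $\phi^\natural$ are regular on the pullback of an \'etale neighborhood of the origin in $\mathbb A^M/\!/T$. This pullback contains the subspace $y'=0$. The point $p$ lies on $V^\natural_K$, and the closure of its $T$-orbit contains the origin. By lower semi-continuity, $V^\natural_K$ satisfies \eqref{eq:aux} at $p$ with the same bound.

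Next consider
\[
\widetilde\phi(y,z)=s^{-\wt\phi}\phi(x)=\sum_kz^k\phi_{(k)}(y).
\]
For any fixed $L'$ and large $i$, no negative power of $z$ occurs modulo $(y')^{L'}$. Modulo $(y')^{L'}$ and $z^{L'}$, each $\widetilde\phi$ is a polynomial. The Taylor expansions at $(p,0)$ thus solve the equations for a datum modulo the $L'$-th power of the maximal ideal. They are equivariant for the fixed cyclic group $G^*$ generated by $\exp(2\pi i(\theta^*,r\sigma))$, with fixed characters. Lemma \ref{lem:Artin}, over $K\simeq\CC$, gives a $G^*$-equivariant algebraic datum $\phi'$ at $(p,0)$ which agrees with these expansions to order $L$.

Let $W$ be the germ that it defines, and let $H=W\cap(z=0)$. The datum of $H$ agrees with that of $(V^\natural_K,p)$ to order $L$. By Lemma \ref{lem:stable}, $H$ has dimension $n$ and
\begin{equation}\label{eq:Hklt}
\bigl(H,\tfrac1m\dv f'+\delta\dv(\mu'f')\bigr)\text{ is klt.}
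\end{equation}
Hence $W$ is Gorenstein of dimension $n+1$, and $(W,H+\frac1m\dv f')$ is plt.

\emph{Step 5. Inversion of adjunction.}
On the arc $(y-p,z)$ of Step 3, every coordinate has order at least $1/q$. So $\phi'$ and $\widetilde\phi$ agree on it to order at least $L/C$. The $\widetilde F_k$ vanish on it, and $\widetilde\mu\widetilde f$ has bounded order. Lemma \ref{lem:Hensel} therefore gives a valuation of $W$, centered at $(p,0)$, which is $\ZZ$-valued on $W/G^*$. By \eqref{eq:A} and \eqref{eq:forward}, its log discrepancy for $(W,H+\frac1m\dv f')$ is
\[
a_i+d-\chi\sigma=a+d.
\]
Apply Theorem \ref{thm:PIA} to the crepant quotient of this pair by $G^*$. We obtain a divisorial valuation $u$ of $H$, centered at $p$ and $\ZZ$-valued on $H/G^*$, such that
\[
A_{H,\frac1m\dv f'}(u)\le a+d.
\]
It is induced by a tuple $\eta$ such that $\eta-p$ is an arc of type $k\theta^*$, for some $1\le k\le q$. By \eqref{eq:Hklt}, $u(\mu'f')\le(a+d)/\delta$. This bound does not depend on $L$.

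\emph{Step 6. Return to $V$.}
Put $\sigma'=k\sigma+L/r>\sigma$ and $\tau=\lambda t^{\sigma'}$, with $\lambda$ a new transcendental. Consider the tuple $(\tau^{e_j}\eta_j)_j$. For large $i$, all its coordinates have order at least $\sigma'$. Its type is
\[
k\theta^*+\sigma'e=k\theta+Le/r\in N_G.
\]
By \eqref{eq:error} and the construction of $\phi'$, the value of $\phi$ on it is $\tau^{\wt\phi}\phi'(\eta,0)$, up to an error of order at least $L/C$. If $L$ was chosen large enough, Lemma \ref{lem:Hensel} corrects it to an arc on $V_K$. Together with $\tau$, this arc induces a divisorial valuation $w$ of $K(V)(\tau)$. As in \eqref{eq:A}, computing over $K$, we have
\[
\lord_w(\Omega\wedge\dlog\tau)-\tfrac1mw(f)=A_{H,\frac1m\dv f'}(u)+\chi\sigma'\le a+d+\chi\sigma'.
\]

For $j\in J$, put $\zeta_j=p_j-x_j/\tau^{e_j}$. Then $w(\zeta_j)\ge1$. Over $\CC$, the form $\Omega\wedge\dlog\tau\wedge dp_J$ equals $\Omega\wedge\dlog\tau\wedge d\zeta_J$. Lemma \ref{lem:mono} now gives
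\[
A_{V,\frac1m\dv f}(w|_{\CC(V)})\le a+d+\chi\sigma'-\sum_{j\in J}w(\zeta_j)\le a+\chi\sigma'<a+\chi\sigma=a_i.
\]
The restriction of $w$ to $\CC(X)$ is $\ZZ$-valued and centered at $x$. This contradicts the definition of $a_i$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We use the regularity assumption once more, to bound the dimension of the limit torus.

\begin{lem}\label{lem:rank}
In the setting of Subsection \ref{subsec:limit}, suppose that the $V_i\to X_i$ are covers as in Subsection \ref{subsec:setup} and that $a_i\ge\epsilon>0$. Then $\dim T\le1$.
\end{lem}
\begin{proof}
The equations of $V_0$ and the initial form of $f$ are semi-invariant polynomials of bounded degree. So $T$ acts on $(V_0,\Delta_0)$ for large $i$. We identify $\xi$ with its vector of weights, which lies in $[1/C,C]^M$.

First we show that $\xi\notin\mathfrak t$ for large $i$. Otherwise $\mathfrak t$ contains a positive vector $\eta$ with $\sum_j\eta_j<\epsilon$. Choose $\eta^{(i)}\in N_{G_i}\cap\mathfrak t$ converging to $\eta$. Lift the equations of $V_0$ to semi-invariant equations of $V$. When $\xi\in\mathfrak t$, the additional monomials have degree tending to infinity, so these equations have the same initial forms for $\eta^{(i)}$ as for $\xi$. The graded ring of the $\eta^{(i)}$-filtration is thus an $n$-dimensional quotient of the domain $\mathcal O(V_0)$, hence equal to it. So $\eta^{(i)}$ defines a valuation of $V$ which is $\ZZ$-valued on $X$. It is monomial in $n$ of the coordinates, so its log discrepancy is at most $\sum_j\eta^{(i)}_j<\epsilon$. This is a contradiction.

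Now suppose that $\dim T\ge2$. Each $\eta\in N_G\cap\mathfrak t$ defines a $G$-invariant weight valuation on $\CC(V_0)$, whose restriction $u_\eta$ to $\CC(S)$ is $\ZZ$-valued. This restriction is unchanged if we add a multiple of $\xi$ to $\eta$. Adding $C|\eta|\xi$ makes the weights positive, and therefore
\[
A_{S,\Delta_S}(u_\eta)\le A_{V_0,\Delta_0}(\eta+C|\eta|\xi)\le C'|\eta|
\]
for a constant $C'$. Since $\xi\notin\mathfrak t$, distinct rays in $\mathfrak t$ give non-proportional valuations $u_\eta$. The lattices $N_{G_i}\cap\mathfrak t$ become dense. So for large $i$ there are three distinct divisors over $S$ with log discrepancy less than $1/N$. This contradicts \eqref{eq:two}.
\end{proof}

\begin{thm}\label{thm:main}
Fix positive integers $n$ and $m$. Consider the $n$-dimensional klt germs $(X,\Delta,x)$ of regularity at most one such that $K_X$ is $\QQ$-Cartier and $m\Delta$ is integral.
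\begin{enumerate}
\item The numbers $\mld_x(X,\Delta)$ satisfy the ACC, and their accumulation points are rational.
\item The Cartier index of $K_X+\Delta$ at $x$ is bounded in terms of $n$, $m$ and $\mld_x(X,\Delta)$.
\end{enumerate}
\end{thm}
\begin{proof}
Take a sequence of such germs whose minimal log discrepancies $a_i$ are bounded away from zero and whose Cartier indices tend to infinity. By Theorem \ref{thm:structure}, the covers $V_i$ have local volumes bounded below. By Lemma \ref{lem:rank} and Proposition \ref{prop:move}, a subsequence of $(a_i)$ converges to a rational number strictly from above. In particular $(a_i)$ is not constant, which proves (2).

Minimal log discrepancies lie in $(0,n]$, so germs of bounded index give only finitely many values. Hence the indices tend to infinity along any sequence with distinct $a_i$. By the previous paragraph, such a sequence cannot be increasing, and a positive limit of it is rational. This proves (1).
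\end{proof}

\end{document}
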